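\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb,mathrsfs,times}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\B{\mathbb{B}}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\Z{\mathbb{Z}}
\newcommand\I{\mathrm{i}}
\newcommand\di{\partial}
\newcommand\dibar{\overline\partial}
\newcommand\av{\operatorname{av}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\begin{center}
{\bf\LARGE Compact quotients of the ball carry no nonsingular holomorphic foliations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.7cm}

\begin{quote}
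{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We show that a compact quotient of the unit ball $\B^n\subset\C^n$ has no nonsingular holomorphic foliation of any dimension $0<d<n$. In particular, it admits no holomorphic submersion onto any complex manifold of smaller positive dimension. For fibrations with one-dimensional fibres we prove two further results. No holomorphic map $\B^n\to\B^{n-1}$ is a uniform submersion in the hyperbolic metrics, whether or not a group acts, and every Kodaira fibration satisfies $c_1^2\le(3-\frac1{38})c_2$.

\vspace*{0.2cm}
\noindent{\bf Keywords}\hspace*{0.1cm} holomorphic foliation, ball quotient, holomorphic motion, Kodaira fibration

\vspace*{0.1cm}
\noindent{\bf MSC (2020):}\hspace*{0.1cm} 32M25; 32H02, 32G15, 14J29}
\end{quote}

\section{Introduction}\label{sec:intro}

Our main result settles, for leaves of every dimension, the question whether a holomorphic foliation of the ball can be invariant under a cocompact lattice. We write $\B^n$ for the open unit ball of $\C^n$ and $\D=\B^1$ for the disc. A {\em cocompact lattice} is a discrete group of holomorphic automorphisms of $\B^n$ with compact quotient.

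\begin{theorem}\label{th:main}
Let $0<d<n$. No nonsingular holomorphic foliation of $\B^n$ with leaves of dimension $d$ is invariant under a cocompact lattice. Equivalently, a compact complex manifold covered by $\B^n$ carries no nonsingular holomorphic foliation of dimension $d$.
\end{theorem}

Nothing is assumed about the leaves, which may be dense in the quotient, or about the holonomy. The proof gives the following more precise statement. By a {\em complex hyperbolic manifold} we mean a K\"ahler manifold which is locally holomorphically isometric to the ball with its invariant metric. It need not be compact or complete.

\begin{theorem}\label{th:invariant}
Let $X$ be a complex hyperbolic manifold of dimension $n$ with a nonsingular holomorphic foliation of dimension $d$, where $0<d<n$. Then every compact irreducible analytic subset of $X$ which is a union of leaves has dimension $d$.
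\end{theorem}

\begin{corollary}\label{cor:maps}
Let $\Gamma$ be a torsion free cocompact lattice and $Y$ any connected complex manifold.
\begin{itemize}
\item[\rm (a)] A holomorphic map $\B^n\to Y$ of constant rank, which is equivariant for an action of $\Gamma$ on $Y$ by holomorphic automorphisms, is constant or an immersion.
\item[\rm (b)] If $f\colon\B^n/\Gamma\to Y$ is a surjective holomorphic map and $0<\dim Y<n$, then the set of critical values of $f$ is nonempty and meets every compact complex curve in $Y$.
\end{itemize}
\end{corollary}

We were led to these questions by Forstneri\v c's construction \cite{Forstneric} of a properly embedded disc in $\B^2$ with finite area and dense boundary curve. He asked whether $\B^2$ can be fibred over $\D$ by such discs. The motivation, due to Bracci, was to find a function theoretic reason why a fibration $\B^2\to\D$ cannot have a cocompact symmetry group.

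The closest earlier result is the theorem of Koziarz and Mok \cite{KoziarzMok} that there is no holomorphic submersion $\B^n\to\B^m$, $0<m<n$, which is equivariant for a cocompact lattice. Their method also covers equivariant maps to $\C^m$ and $\mathbb{CP}^m$. Thus it concerns foliations whose transverse geometry is that of a complex space form. Submersions of compact quotients of $\B^2$ onto curves had been excluded by Liu \cite{Liu} and Kapovich \cite{Kapovich}. For $n=2$, Theorem \ref{th:main} can be deduced from these results and Brunella's classification \cite{Brunella} of nonsingular foliations on surfaces. There is no such classification in higher dimensions, and as far as we know Theorem \ref{th:main} is new for every $n\ge3$.

We do not study fibrations by the particular discs of \cite{Forstneric}. However, the next result is a function theoretic obstruction of the kind that Bracci was looking for. Call a holomorphic submersion $f\colon\B^n\to\B^m$ {\em uniform} if there is a constant $c>0$ such that $|df(v)|\ge c|v|$ for all tangent vectors $v$ orthogonal to the fibres. Lengths and orthogonality refer to the invariant metrics.

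\begin{theorem}\label{th:uniform}
For $n\ge2$ there is no uniform holomorphic submersion $\B^n\to\B^{n-1}$.
\end{theorem}

A submersion between balls which is equivariant for a cocompact group of automorphisms, discrete or not, is uniform. Hence Theorem \ref{th:uniform} contains the Koziarz--Mok theorem for one-dimensional fibres. Its proof uses Bers's simultaneous uniformization, in the spirit of Earle and Fowler \cite{EarleFowler}. Imayoshi and Nishimura \cite{ImayoshiNishimura} used related ideas to distinguish the ball from universal coverings of families of Riemann surfaces of finite type.

There is also a numerical obstruction. A {\em Kodaira fibration} is a holomorphic submersion of a compact complex surface $S$ onto a curve whose fibres are connected and not all biholomorphic. Compact quotients of $\B^2$ have slope $c_1^2/c_2=3$, while Liu \cite{Liu} showed that a Kodaira fibration has slope less than $3$. LeBrun asked whether these slopes can be effectively bounded away from $3$; see \cite{LeBrun} and the paper of Catanese and Rollenske \cite{CataneseRollenske}, which gives examples of slope $8/3$. The answer is affirmative.

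\begin{theorem}\label{th:slope}
Let $S\to B$ be a nonisotrivial, relatively minimal, semistable fibration of a smooth projective surface over a curve of genus $b$, with fibres of genus $g\ge2$ and with $s$ singular fibres. Then
\begin{equation}\label{eq:canonical}
	K_{S/B}^2\le \frac{37}{38}\,(2g-2)(2b-2+s).
\end{equation}
In particular, every Kodaira fibration satisfies $c_1^2(S)\le\bigl(3-\frac1{38}\bigr)c_2(S)$.
\end{theorem}

With the constant $1$, \eqref{eq:canonical} is Vojta's canonical class inequality \cite{Vojta}, which is strict by Tan \cite{Tan} and Liu \cite{Liu}. Like Liu, we apply a Schwarz lemma to the moduli map. The gain comes from a gap, independent of the genus, between the Teichm\"uller norm and the normalized Weil--Petersson norm. The existence of such a gap goes back to the work of Astala, Ivrii, Per\"al\"a and Prause on quasicircles \cite{AIPP}, and the underlying extremal problem is a form of Hedenmalm's zero packing \cite{Hedenmalm}. What we add is an elementary estimate with an explicit constant (Lemma \ref{lem:gap}) and its application to Chern numbers. We do not expect the constant to be sharp.

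Let us describe the proof of Theorem \ref{th:main}. Given an equivariant submersion $f$ between balls, Koziarz and Mok consider the difference $h-f^*h'$ of the two K\"ahler forms. It is semipositive by the Schwarz lemma, and a Chern class identity in the style of Feder \cite{Feder} forces it to be degenerate. We follow this plan, but a general foliation provides neither a form $h'$ nor a formula for the Chern classes of its normal bundle. Instead we use the form
\[
	\zeta=c_1(F^*)-d\cdot h,
\]
where $F$ is the tangent bundle of the foliation. The Gauss equation shows that $\zeta$ is semipositive; Cao and Mok \cite{CaoMok} used the analogous fact for immersions. We prove that $\zeta^{d+1}$ cannot vanish identically, even locally (Lemma \ref{lem:local}). The main new point is that Bott's vanishing theorem and the two relations $c_{d+1}(F)=c_{d+2}(F)=0$ together imply that $\zeta^{d+1}\wedge h^{n-d-1}$ has integral zero (Lemma \ref{lem:algebra}). These facts are combined in Sect.\ \ref{sec:proof}. Theorems \ref{th:slope} and \ref{th:uniform} are proved in Sects.\ \ref{sec:slope} and \ref{sec:uniform}, which are not needed for Theorem \ref{th:main}.

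Our methods leave the following questions open.

\begin{problem}
Does Theorem \ref{th:main} hold for every irreducible bounded symmetric domain? Is there a uniform holomorphic submersion $\B^n\to\B^m$ for some $0<m\le n-2$?
\end{problem}

\section{The slope of a Kodaira fibration}\label{sec:slope}

Here we prove Theorem \ref{th:slope}. Let $R$ be a compact Riemann surface of genus $g\ge2$ with its metric $\rho|dz|^2$ of curvature $-1$ and area element $dA$. We write $\av(u)$ for the mean value of a function $u$ on $R$, and $\|u\|=\av(u^2)^{1/2}$.

\begin{lemma}\label{lem:gap}
If $q$ is a holomorphic quadratic differential on $R$ and $u=|q|/\rho$, then
\[
	\av(u)^2\le\frac{37}{38}\,\av(u^2).
\]
\end{lemma}

\begin{proof}
We may assume that $q\ne0$. Since
\[
	\min_{\lambda>0}\|\lambda u-1\|^2=1-\frac{\av(u)^2}{\av(u^2)}
\]
and $q$ can be rescaled, it suffices to show that $\|u-1\|^2\ge1/38$ for every $q\neq0$. Put $v=\max\{1-u,0\}$ and $w=\max\{u-1,0\}$. Then $0\le v\le1$ and $\|u-1\|^2=\|v\|^2+\|w\|^2$. We estimate $\av(v^2|\nabla u|^2)$ from both sides.

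Away from the zeros of $q$ we have $\Delta\log u=-2$. Let $\psi(x)=\int_0^{\min\{x,1\}}t(1-t)^2dt$. Then
\[
	\operatorname{div}\bigl(\psi(u)\nabla\log u\bigr)=v^2|\nabla u|^2-2\psi(u).
\]
Integrate this over the complement of small discs around the zeros of $q$. The boundary terms tend to zero as the discs shrink, because $\psi(u)=O(u^2)$. Moreover,
\[
	2\psi(u)=\frac16-v^2\Bigl(\frac23v-\frac12v^2\Bigr)\ge\frac16-\frac29v^2.
\]
It follows that
\begin{equation}\label{eq:lower}
	\av(v^2|\nabla u|^2)\ge\frac16-\frac29\|v\|^2.
\end{equation}

Given $p\in R$, choose a universal covering $\D\to R$ which takes $0$ to $p$. For a function $\phi$ on $R$, let $M\phi(p)$ be the mean value of its lift over the circle $|z|=r:=1/\sqrt5$. The geodesic flow preserves the Liouville measure, so $\av(M\phi)=\av(\phi)$. Jensen's inequality then gives $\|M\phi\|\le\|\phi\|$.

The lift of $u$ has the form $(1-|z|^2)^2|\varphi(z)|$ with $\varphi$ holomorphic, and the metric at $0$ is $4|dz|^2$. If $q(p)\ne0$, Cauchy's formula yields
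\[
	|\nabla u|(p)=\frac12|\varphi'(0)|\le k\,Mu(p),\qquad
	k=\frac1{2r(1-r^2)^2}=\frac{25\sqrt5}{32}.
\]
As $u\le1+w$ and $v\le1$, we get $v|\nabla u|\le k(v+Mw)$. Therefore
\begin{equation}\label{eq:upper}
	\av(v^2|\nabla u|^2)\le k^2(\|v\|+\|w\|)^2\le2k^2\|u-1\|^2.
\end{equation}
Since $2k^2+\frac29=\frac{3125}{512}+\frac29<\frac{19}3$, the inequalities \eqref{eq:lower} and \eqref{eq:upper} give $\|u-1\|^2\ge\frac1{38}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:slope}]
Let $B_0\subset B$ be the set of regular values. The family defines a nonconstant holomorphic map from the universal covering of $B_0$ to the Teichm\"uller space, which is a bounded domain. Hence this covering is the disc, with coordinate $t$, and the Gauss--Bonnet formula gives
\begin{equation}\label{eq:GB}
	\int_{B_0}\frac{\I\,dt\wedge d\bar t}{(1-|t|^2)^2}=\pi(2b-2+s).
\end{equation}
Let $\mu_t=\bar q_t/\rho_t$ be the harmonic Beltrami differential on the fibre $R_t$ which represents the Kodaira--Spencer class of $\di/\di t$. Here $q_t$ is a holomorphic quadratic differential.

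We use two classical theorems. By Wolpert \cite{Wolpert1986,Wolpert1990}, the Weil--Petersson form represents a multiple of the class $\kappa_1$ on the moduli space of stable curves; explicitly,
\begin{equation}\label{eq:Wolpert}
	K_{S/B}^2=\frac1{2\pi^2}\int_{B_0}\Bigl(\int_{R_t}|\mu_t|^2dA\Bigr)\I\,dt\wedge d\bar t.
\end{equation}
By Royden \cite{Royden}, the Teichm\"uller metric is the Kobayashi metric. Thus every holomorphic quadratic differential $q$ on $R_t$ satisfies
\[
	\Bigl|\int_{R_t}\mu_t\,q\Bigr|\le\frac1{1-|t|^2}\int_{R_t}|q|.
\]
Taking $q=q_t$ and $u=|\mu_t|$, we obtain $(1-|t|^2)\av(u^2)\le\av(u)$. Squaring this and applying Lemma \ref{lem:gap} gives
\[
	\int_{R_t}|\mu_t|^2dA=2\pi(2g-2)\av(u^2)\le\frac{37}{38}\cdot\frac{2\pi(2g-2)}{(1-|t|^2)^2}.
\]
Together with \eqref{eq:GB} and \eqref{eq:Wolpert}, this proves \eqref{eq:canonical}. A Kodaira fibration is projective and has $g\ge2$, $s=0$, $c_2(S)=(2g-2)(2b-2)$, and $c_1^2(S)=K_{S/B}^2+2c_2(S)$. The last assertion follows.
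\end{proof}

\section{A local rigidity result}\label{sec:local}

Tangent vectors are taken to be of type $(1,0)$, and Hermitian products are linear in the first argument. To a real form $\alpha=\frac{\I}{2\pi}\sum\alpha_{j\bar k}\,dz_j\wedge d\bar z_k$ we associate the Hermitian form $\alpha\{v\}=\sum\alpha_{j\bar k}v_j\bar v_k$. We normalize the invariant metric of $\B^n$ by
\[
	|v|^2=h\{v\},\qquad h=-\frac{\I}{2\pi}\,\di\dibar\log(1-|z|^2).
\]
Holomorphic maps between balls do not increase these metrics. The Chern connection $\nabla$ is torsion free, and its curvature is
\begin{equation}\label{eq:curvature}
	\Theta(v,\bar w)x=-\langle v,w\rangle x-\langle x,w\rangle v.
\end{equation}
This gives the well known formula
\begin{equation}\label{eq:chern}
	c(T^*\B^n)=(1+h)^{n+1}
\end{equation}
for the total Chern form.

Let $Z\subset\B^n$ be a connected, locally closed complex submanifold, and let $F\subset TZ$ be an integrable holomorphic subbundle of rank $d$. Give $F$ the induced metric and $N=(T\B^n|_Z)/F$ the quotient metric. For a vector $v$, let $v_F$ be its orthogonal projection to $F$ and $[v]$ its class in $N$. The second fundamental form of the subbundle $F$ is the tensor
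\[
	\sigma(v,x)=[\nabla_vx]\in N,\qquad v\in TZ,\ x\in F.
\]
Its restriction to $F\times F$ is symmetric since $F$ is integrable. By \eqref{eq:curvature} and the Gauss equation for a holomorphic subbundle \cite[Sect.\ I.6]{Kobayashi}, the closed form $\zeta=c_1(F^*)-d\cdot h$ on $Z$ satisfies
\begin{equation}\label{eq:zeta}
	\zeta\{v\}=|v_F|^2+\sum_{j=1}^d|\sigma(v,e_j)|^2,\qquad v\in TZ,
\end{equation}
where $e_1,\dots,e_d$ is an orthonormal basis of $F$. In particular, $\zeta$ is semipositive and has rank at least $d$.

\begin{lemma}\label{lem:local}
If $0<d<\dim Z$, then $\zeta^{d+1}$ does not vanish identically on $Z$.
\end{lemma}

\begin{proof}
Suppose that it does. Then $\zeta$ has rank $d$ everywhere. By \eqref{eq:zeta} its kernel lies in $H=F^\perp\cap TZ$, so it equals $H$ for dimension reasons. Using \eqref{eq:zeta} again, we see that $\sigma(v,\cdot)=0$ for $v\in H$. In other words,
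\begin{equation}\label{eq:horizontal}
	\sigma(v,x)=\sigma(v_F,x),\qquad v\in TZ,\ x\in F.
\end{equation}

Let $v$ and $x$ be local holomorphic sections of $TZ$ and $F$, and let $w\in TZ$. Since $\nabla_{\bar w}\nabla_vx=-\Theta(v,\bar w)x$, formula \eqref{eq:curvature} gives
\begin{equation}\label{eq:codazzi}
	\dibar_{\bar w}\,\sigma(v,x)=\langle x,w\rangle[v].
\end{equation}
Taking $v$ to be a section of $F$ shows that $\sigma|_{F\times F}$ is a holomorphic tensor on $Z$.

Fix a point $p\in Z$ and a unit vector in $H_p$, and extend it to a holomorphic section $v$ of $TZ$. Then $v_F$ is a smooth section of $F$. Define an antilinear map $a\colon F_p\to F_p$ by $a(w)=\dibar_{\bar w}v_F$. Differentiating \eqref{eq:horizontal} and using \eqref{eq:codazzi}, we get at $p$
\begin{equation}\label{eq:a1}
	\sigma(a(w),x)=\langle x,w\rangle[v],\qquad x,w\in F_p.
\end{equation}
Hence $a$ is injective, and so bijective. It follows that the image of $\sigma|_{F_p\times F_p}$ is the line $\C[v]$. The unit vector in $H_p$ was arbitrary, so $H$ has rank one and $\dim Z=d+1$.

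Write $\sigma(x,y)=b(x,y)[v]$ for $x,y\in F_p$. If $y$ is a holomorphic section of $F$, then $\langle v-v_F,y\rangle=0$. Applying $\bar w$ to this identity gives $\langle a(w),y\rangle=\langle v,\nabla_wy\rangle$ at $p$, that is,
\begin{equation}\label{eq:a2}
	b(w,y)=\langle y,a(w)\rangle,\qquad y,w\in F_p.
\end{equation}
By \eqref{eq:a1}, \eqref{eq:a2} and the symmetry of $b$,
\[
	|a(w)|^2=b(w,a(w))=b(a(w),w)=|w|^2.
\]
Thus the matrix of $b$ in an orthonormal basis of $F_p$ is unitary. Now \eqref{eq:zeta} and \eqref{eq:horizontal} show that
\begin{equation}\label{eq:twice}
	\zeta\{w\}=2|w_F|^2\qquad\text{for all } w\in TZ.
\end{equation}

Choose local holomorphic coordinates $(x_1,\dots,x_d,t)$ on $Z$ in which the leaves are the level sets of $t$, and let $\nu=|[\di_t]|^2>0$. By \eqref{eq:twice},
\[
	h-\frac12\zeta=\frac{\I}{2\pi}\,\nu\,dt\wedge d\bar t\qquad\text{on } Z.
\]
The left hand side is closed, so $\nu$ is constant on the leaves. Set $g_{j\bar k}=\langle\di_{x_j},\di_{x_k}\rangle$ and write $\sigma(\di_{x_j},\di_{x_k})=b_{jk}[\di_t]$. The functions $b_{jk}$ are holomorphic, and the unitarity proved above implies
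\[
	\det(g_{j\bar k})=\nu^{d/2}\,|\det(b_{jk})|.
\]
Consequently $c_1(F^*)=\frac{\I}{2\pi}\di\dibar\log\det(g_{j\bar k})$ restricts to zero on every leaf. This is impossible since $c_1(F^*)=d\cdot h+\zeta$ is positive.
\end{proof}

\section{Uniform fibrations of the ball by discs}\label{sec:uniform}

Theorem \ref{th:uniform} will follow from Lemma \ref{lem:local} and the next lemma.

\begin{lemma}\label{lem:section}
Let $f\colon\B^n\to\B^{n-1}$ be a uniform holomorphic submersion with $f(p)=0$. Then there is a holomorphic map $\gamma\colon\D\to\B^n$ such that $\gamma(0)=p$ and $f(\gamma(t))=(t,0,\dots,0)$ for all $t\in\D$.
\end{lemma}

\begin{proof}
{\em Step 1: A quasiconformal trivialization.}
Any point of $\B^n$ and its image can be moved to the origins by automorphisms. The Cauchy estimates therefore show that every covariant derivative of $df$ is bounded on $\B^n$. Since $f$ is uniform, the same holds for the right inverse of $df$ with values orthogonal to the fibres, which defines the horizontal lift of vectors. The ball is complete, so all smooth paths lift horizontally and $f$ is a smooth fibre bundle over $\B^{n-1}$. Its base and total space are contractible. Hence the fibres are connected and simply connected, and being bounded they are biholomorphic to $\D$.

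By the implicit function theorem and the same uniform bounds, every point of a fibre is the centre of a holomorphic disc in that fibre whose derivative at $0$ has length at least a fixed positive constant. Thus the Poincar\'e metric of each fibre is at most a fixed multiple of the induced metric.

Put $R_t=f^{-1}(t,0,\dots,0)$ and $S=\bigcup_{t\in\D}R_t$. Let $\Psi_t\colon R_0\to R_t$ be the time-one map of the horizontal lift of the constant real vector field $(t,0,\dots,0)$. For $t$ in a compact subset of $\D$, these lifts have bounded covariant derivatives over the relevant segments. By Gronwall's inequality the maps $\Psi_t$ are then uniformly bi-Lipschitz, and all covariant derivatives of $\Psi_t(x)$ in $(t,x)$ are bounded independently of $x\in R_0$.

Identify $R_0$ conformally with $\D$. The Beltrami coefficient $\mu_t$ of $\Psi_t$ satisfies $\|\mu_t\|_\infty<1$ and $\mu_0=0$, and $t\mapsto\mu_t$ is a smooth map into $L^\infty(\D)$.

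\smallskip
{\em Step 2: Simultaneous uniformization.}
Extend $\mu_t$ by zero to $\C$. Let $w_t\colon\C\to\C$ be the quasiconformal map with this coefficient and with $w_t(z)=z+O(1/z)$ at infinity. Put $D_t=w_t(\D)$.

We use the dependence of $w_t$ on parameters, due to Ahlfors and Bers \cite{AhlforsBers}. For each $z\in\C$ the value $w_t(z)$ is continuously differentiable in $t$, and by interior regularity it is smooth in $(t,z)\in\D\times\D$. For fixed $t$, the function
\[
	V=\frac{\di w_t}{\di\bar t}\circ w_t^{-1}
\]
is the Cauchy transform of a bounded function which vanishes outside $D_t$. Thus $V$ is continuous on $\C$, tends to $0$ at infinity, and has a bounded distributional derivative $\dibar V$ which vanishes almost everywhere outside $D_t$.

Define a smooth function $G$ on $S$ by $G(\Psi_t(x))=w_t(x)$. It maps each $R_t$ conformally onto $D_t$. In local holomorphic coordinates $(t,y)$ on $S$, write $\Psi_t(x)=(t,y(t,x))$. As $G_{\bar y}=0$, the chain rule gives
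\begin{equation}\label{eq:VEW}
	V=E+W\ \text{ on } D_t,\qquad E=G_{\bar t},\quad W=G_y\,y_{\bar t},
\end{equation}
where $R_t$ is identified with $D_t$ by $G$. Both $E$ and $W$ are independent of the choice of $y$, and $E$ is holomorphic on $D_t$.

The vector field $y_{\bar t}\,\di_y$ is the $(1,0)$-part of $\Psi_*(\di_{\bar t})$. By Step 1 it is bounded in the induced metric of $R_t$, and hence in the Poincar\'e metric. Koebe's theorem gives
\begin{equation}\label{eq:W}
	|W(z)|\le C\dist(z,\C\setminus D_t),\qquad z\in D_t.
\end{equation}
Extend $W$ by zero to $\C$. Let $\chi_\epsilon$ be a Lipschitz cutoff function with $|\nabla\chi_\epsilon|\le1/\epsilon$ which equals $0$ where $\dist(\cdot,\C\setminus D_t)\le\epsilon$ and equals $1$ where this distance is at least $2\epsilon$. By \eqref{eq:VEW},
\[
	\dibar(\chi_\epsilon W)=\chi_\epsilon\dibar V+W\dibar\chi_\epsilon.
\]
By \eqref{eq:W}, the last term is bounded independently of $\epsilon$, and it is supported on a set whose area tends to zero. Letting $\epsilon\to0$ gives $\dibar W=\dibar V$ on $\C$ in the sense of distributions. So $V-W$ is an entire function vanishing at infinity, and $V=W$.

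It follows that $E=0$, and that $V=0$ outside $D_t$. The first identity says that $G$ is holomorphic on $S$. Hence $(t,G)$ maps $S$ biholomorphically onto $\{(t,z):t\in\D,\ z\in D_t\}$. The second says that $w_t(z)$ is holomorphic in $t$ whenever $|z|\ge1$.

\smallskip
{\em Step 3: The section.}
We have shown that $w_t$ restricts to a holomorphic motion of $\C\setminus\D$ parametrized by $\D$. S\l odkowski's theorem \cite{Slodkowski} says that every holomorphic motion of a subset of $\C$ over $\D$ extends to a holomorphic motion $\tilde w_t$ of $\C$. Since $\tilde w_t$ is injective and maps $\C\setminus\D$ onto $\C\setminus D_t$, it maps $\D$ into $D_t$. The required map $\gamma$ corresponds under $(t,G)$ to the graph of $t\mapsto\tilde w_t(G(p))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:uniform}]
Let $f$ be a uniform holomorphic submersion, and put $F=\ker df$. Fix $p\in\B^n$ and a unit tangent vector $\eta$ at $f(p)$. After composing $f$ with an automorphism, Lemma \ref{lem:section} and the Schwarz lemma give a vector $v$ at $p$ with $df(v)=\eta$ and $|v|\le1$. On the other hand, $df$ does not increase lengths. Hence $df$ induces an isometry of $N=T\B^n/F$ onto $f^*T\B^{n-1}$.

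Let $h'$ be the invariant form of $\B^{n-1}$. By \eqref{eq:chern},
\[
	\zeta=c_1(F^*)-h=(n+1)h-nf^*h'-h=n(h-f^*h').
\]
Thus $\zeta\{v\}=n|v_F|^2$ and $\zeta^2=0$. This contradicts Lemma \ref{lem:local} with $Z=\B^n$ and $d=1$.
\end{proof}

\section{A lemma on polynomials}\label{sec:algebra}

Fix integers $0<d<n$. Let $A$ be a commutative $\C$-algebra with unit, and let $s_0=1,s_1,s_2,\dots$ be elements of $A$. Define polynomials $P_j\in A[T]$ by
\begin{equation}\label{eq:P}
	\sum_{j\ge0}P_j(T)\,t^j=(1+Tt)^{n+1}\sum_{j\ge0}s_jt^j.
\end{equation}
The right hand side $\Phi$ satisfies $(1+Tt)\,\di_T\Phi=(n+1)t\,\Phi$. Comparing the coefficients of $t^{d+2}$ gives
\begin{equation}\label{eq:ODE}
	P_{d+2}'+TP_{d+1}'=(n+1)P_{d+1}.
\end{equation}

\begin{lemma}\label{lem:algebra}
Let $\lambda\colon A[T]\to\C$ be a $\C$-linear map such that
\begin{itemize}
\item[\rm (a)] $\lambda$ vanishes on the ideal generated by $P_{d+1}$ and $P_{d+2}$, and
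\item[\rm (b)] $\lambda(aT^j)=0$ for all $a\in A$ and $0\le j<d$.
\end{itemize}
Then $\lambda$ vanishes on the ideal generated by $\bigl((n-d+1)T+s_1\bigr)^{d+1}$.
\end{lemma}

\begin{proof}
Let $\mathscr I$ be the largest ideal of $A[T]$ contained in $\ker\lambda$, and put $J=\mathscr I\cap A$. Write $P=P_{d+1}$. This polynomial has degree $d+1$ and leading coefficient $\binom{n+1}{d+1}\ne0$, so we can divide by it with remainder.

\smallskip
\noindent{\em Claim:} If $R\in\mathscr I$ has degree at most $d$, then all its coefficients lie in $J$.
\smallskip

Indeed, let $R=a_kT^k+\dots+a_0$ with $k\le d$. For every $a\in A$, condition (b) gives
\[
	0=\lambda(aT^{d-k}R)=\lambda(aa_kT^d).
\]
Together with (b), this shows that $\lambda(a_kQ)=0$ for every $Q$ of degree at most $d$. By division by $P$ and condition (a), the same holds for all $Q\in A[T]$. Hence $a_k\in J$. Then $R-a_kT^k\in\mathscr I$, and the claim follows by induction on $k$.

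Now divide $P_{d+2}$ by $P$:
\[
	P_{d+2}=(\alpha T+\beta)P+R,\qquad
	\alpha=\binom{n+1}{d+2}\Big/\binom{n+1}{d+1}=\frac{n-d}{d+2},
\]
where $\beta\in A$ and $\deg R\le d$. By (a) we have $R\in\mathscr I$, so $R\in J[T]$ by the claim. From now on we compute in $(A/J)[T]$, where $R=0$. Substituting in \eqref{eq:ODE} gives
\[
	\bigl((\alpha+1)T+\beta\bigr)P'=(n+1-\alpha)P=(d+1)(\alpha+1)P.
\]
In terms of the variable $U=T+\beta/(\alpha+1)$, this reads $UP'=(d+1)P$. Expanding $P$ in powers of $U$, we conclude that $P=\binom{n+1}{d+1}U^{d+1}$.

By \eqref{eq:P}, the coefficient of $T^d$ in $P$ is $\binom{n+1}ds_1$. Hence $U=T+s_1/(n-d+1)$. Therefore $((n-d+1)T+s_1)^{d+1}$ is congruent modulo $J[T]$ to a constant multiple of $P$, so it belongs to $\mathscr I$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We first prove the more precise statement.

\begin{proof}[Proof of Theorem \ref{th:invariant}]
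Let $F\subset TX$ be the tangent bundle of the foliation and $N=TX/F$. The forms $h$ and $\zeta$ of Sect.\ \ref{sec:local} are defined globally on $X$. We use the same letters for their de Rham classes. Suppose that $Z\subset X$ is a compact irreducible analytic set of dimension $e>d$ which is a union of leaves. Then $F\subset TZ$ along the regular part $Z_{\rm reg}$. Integration over $Z$ is a closed current, so it defines a linear functional on $H^*(X,\C)$, taken to be zero in degrees other than $2e$.

Let $A\subset H^*(X,\C)$ be the algebra generated by $1$ and the Chern classes of $N$. Write $c(N^*)^{-1}=\sum s_j$ with $s_j\in A$ of degree $2j$, and define
\[
	\lambda\colon A[T]\to\C,\qquad\lambda(Q)=\int_ZQ(h).
\]
We check the hypotheses of Lemma \ref{lem:algebra}. By \eqref{eq:chern} and the Whitney formula,
\[
	c(F^*)=(1+h)^{n+1}c(N^*)^{-1},
\]
so $c_j(F^*)=P_j(h)$ for all $j$. Since $F$ has rank $d$, we get $P_{d+1}(h)=P_{d+2}(h)=0$. This is condition (a).

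Condition (b) is Bott's vanishing theorem \cite{Bott} along $Z$; we recall the argument. Cover $X$ by foliation charts with transverse holomorphic coordinates $t_1,\dots,t_{n-d}$. Let $\mathscr J$ be the ideal of smooth forms generated locally by $dt_1,\dots,dt_{n-d}$. It is independent of the chart and closed under exterior differentiation. The charts trivialize $N$, and the transition matrices are holomorphic functions of the transverse coordinates alone. Gluing the trivial connections by a partition of unity therefore gives a connection on $N$ whose connection matrices have entries in $\mathscr J$. The same then holds for its curvature matrices.

It follows that every element of $A$ of degree $2k$ is represented by a form in $\mathscr J^k$. At a point of $Z_{\rm reg}$, the restrictions of the $dt_j$ span a space of dimension $e-d$. So such a form vanishes on $Z_{\rm reg}$ when $k>e-d$. Only the component of $a\in A$ of degree $2(e-j)$ contributes to $\lambda(aT^j)$, and hence $\lambda(aT^j)=0$ for $j<d$. This is condition (b).

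The class of $\zeta$ is
\[
	P_1(h)-d\cdot h=(n-d+1)h+s_1.
\]
Lemma \ref{lem:algebra} thus gives
\[
	\int_Z\zeta^{d+1}\wedge h^{e-d-1}=0.
\]
On $Z_{\rm reg}$ the integrand equals a positive constant times $h^e$ times the elementary symmetric function of degree $d+1$ in the eigenvalues of $\zeta$ with respect to $h$. These eigenvalues are nonnegative by \eqref{eq:zeta}. So at most $d$ of them are nonzero at each point, and $\zeta^{d+1}=0$ on $Z_{\rm reg}$. This contradicts Lemma \ref{lem:local}, applied to a small open piece of $Z_{\rm reg}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Selberg's lemma, a cocompact lattice has a torsion free subgroup $\Gamma$ of finite index. An invariant foliation descends to the compact complex hyperbolic manifold $X=\B^n/\Gamma$. Theorem \ref{th:invariant}, applied to the analytic set $X$ itself, gives $n=d$, a contradiction.
\end{proof}

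\begin{proof}[Proof of Corollary \ref{cor:maps}]
If an equivariant map $f$ has constant rank $m$ with $0<m<n$, then $\ker df$ defines an invariant nonsingular foliation, contrary to Theorem \ref{th:main}. This proves (a).

In (b), the set $\Sigma$ of critical values is closed, and it is nonempty by (a). The fibres of $f$ define a nonsingular foliation of dimension $d=n-\dim Y$ on $f^{-1}(Y\setminus\Sigma)$. If a compact curve $C\subset Y$ did not meet $\Sigma$, an irreducible component of $f^{-1}(C)$ would be a compact union of leaves of dimension $d+1$. This is excluded by Theorem \ref{th:invariant}.
\end{proof}

\begin{remark}
Neither discreteness nor cocompactness can be dropped from Theorem \ref{th:main}. The complex lines through a boundary point foliate $\B^n$, and this foliation is invariant under the stabilizer of the point, which acts transitively on the ball.

For an example of finite volume, let $\tau=e^{\pi\I/3}$ and $E=\C/(\Z+\tau\Z)$. Blow up the origin of $E\times E$ and remove the strict transforms of the curves $z=0$, $w=0$, $w=z$ and $w=\tau z$. By Hirzebruch \cite{Hirzebruch} and Holzapfel \cite{Holzapfel}, the resulting surface $X$ is a quotient of $\B^2$ of finite volume. The only critical point of the projection $z$ on the blow-up lies on the strict transform of $\{z=0\}$. Hence $z\colon X\to E$ is a submersion, and its fibres form a nonsingular foliation of $X$.
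\end{remark}

\end{document}
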